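# An Incremental Orthogonal Message Passing Framework for Optimizing Orthogonally Invariant Spin Glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the algorithmic threshold of Ising spin glasses with orthogonally invariant couplings. The task is to maximize $\frac1{2n}x^\top Jx+\frac1n h^\top x$ over $x\in\{\pm1\}^n$, where $J=O^\top\mathrm{diag}(d)O$, the matrix $O$ is Haar orthogonal, and the limiting spectrum is any compactly supported law. The threshold $\mathrm{ALG}$ is the value of a one-dimensional stochastic control problem. An incremental orthogonal approximate message passing (OAMP) algorithm reaches $\mathrm{ALG}-\epsilon$ with a number of matrix–vector products independent of $n$. Conversely, an algorithm making at most $c(\epsilon)n$ adaptive products exceeds $\mathrm{ALG}+\epsilon$ only with exponentially small probability, whatever it computes between products. We also characterize all pairs of empirical laws of $x$ and $Ox$ that such algorithms can produce. For the random orthogonal model of Marinari, Parisi and Ritort we prove $0.4654<\mathrm{ALG}<0.4736$, whereas the maximum is asymptotically at least $0.474$.

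## I. Introduction

Consider the problem of maximizing
$$e_n(x)=\frac1{2n}x^\top Jx+\frac1n h^\top x,\qquad J=O^\top\mathrm{diag}(d)\,O,\qquad x\in\{\pm1\}^n,\tag{1}$$
where $O$ is Haar distributed on the orthogonal group and $d,h\in\mathbb R^n$ are deterministic. Every orthogonally invariant ensemble takes this form after conditioning on its eigenvalues. The semicircle law gives the Sherrington–Kirkpatrick (SK) model, and the Marchenko–Pastur law gives the Hopfield model with Gaussian patterns. Eigenvalues $\pm1$ give the random orthogonal model (ROM) [2], a standard mean-field model of a glass.

We ask which values of $e_n$ an efficient algorithm can reach.

For Gaussian disorder there is a sharp answer. Building on [3], incremental AMP attains a threshold given by a stochastic control problem [4], [5]. No Lipschitz algorithm exceeds that threshold [6].

For a general spectrum, the theory of the optimum has recently caught up. After high-temperature results [7]–[9], the preprint [10] obtained the limiting pressure at all temperatures and the zero-field ground-state energy. The algorithmic question has remained open, since the known algorithms and their converses both rely on independent Gaussian entries. To our knowledge, no threshold was available for the ROM, even as a conjecture.

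### A. Overview of Contributions

Theorem 1 gives the threshold for every compactly supported limiting spectrum and every bounded field. It comes with a polynomial-time algorithm and a matching converse. The converse covers all algorithms that make up to $cn$ adaptive products with $O$ and $O^\top$, with no continuity or separability requirement.

Theorem 2 treats a general target for the empirical laws of $x$ and $Ox$. Either the target can be approached to accuracy $\epsilon$ with $O(\epsilon^{-2})$ products, or approaching it requires order $n$ products. We give the exact criterion.

Theorem 3 shows that the ROM has a strict gap between its threshold and its maximum.

The method comes from Çakmak, Yan, Fengler, Caire and Liu [1]. They analyze a fixed number of non-separable OAMP iterations by replacing each product with a Haar matrix by a Gram–Schmidt step on a fresh Gaussian vector. We run this representation in two directions:

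- For the converse, we apply it to linearly many arbitrary queries.
- For the algorithm, we invert it, so that each answer becomes an exactly Gaussian vector.

Theorem 3 also uses their approach of averaging over the disorder through Gram matrices.

### B. Related Works

The representation in [1] is a form of Lu's Householder Dice [11]. Making each query orthogonal to the noise already received is the principle of OAMP and vector AMP [12], [13].

Building the output as a martingale in a single-site control problem is the idea of [4], [5]. It was developed for Gaussian perceptron and projection problems by Montanari and Zhou [14], and by Huang, Sellke and Sun in work on the algorithmic threshold of the random perceptron. Martingale formulas with inequality constraints appear in Mourrat's form of the Parisi formula [15].

In estimation, orthogonalization shows that AMP is optimal for a bounded number of iterations [16], [17]. Rotational invariance underlies the matrix–vector lower bounds of [18]. Combining a net with the Föllmer drift is in the spirit of [19].

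### C. Organization

Section II sets up the query model and explains the constraints that define the threshold. Section III states the main results, and Section IV evaluates them in examples. Section V proves Theorems 1 and 2, and Section VI lists what remains open. The appendices contain the auxiliary proofs.

### D. Notations

For a matrix $F$ with orthonormal columns, $\mathcal{GS}(v\mid F)$ is the unit vector in the direction of $v-FF^\top v$. If that vector vanishes, it is any measurably chosen unit vector orthogonal to $F$. We write $\mathrm{mmse}(X\mid\mathcal F)=\mathbb E(X-\mathbb E[X\mid\mathcal F])^2$, and $\|X\|$ is the $L^2$ norm of a scalar random variable. The empirical law of the pairs $(x_i,h_i)$ is $\mathrm{emp}(x,h)$, and $W_2$ is the quadratic Wasserstein distance. Logarithms are natural.

## II. Basic Algorithmic Aspects

### A. Queries and Frames

**Definition 1.** A *$T$-query algorithm* knows $d$ and $h$ and may use private randomness. It adaptively makes at most $T$ queries $v\mapsto Ov$ or $v\mapsto O^\top v$, and then outputs $x$ with $\|x\|^2=n$. Its choices are arbitrary measurable functions of what it has seen.

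A product with any matrix function of $J$ costs two queries. The definition therefore covers gradient descent, discretized Langevin dynamics, Krylov methods and message passing.

Without loss of generality the algorithm keeps two *frames*. These are matrices $F,F'$ with orthonormal columns and $OF=F'$. To compute $Ov$, it queries $f=\mathcal{GS}(v\mid F)$ and appends $f$ and $f'=Of$ to the frames. Products with $O^\top$ are handled symmetrically.

**Lemma 1** (cf. [1], [11]). *Given the history, the answer to the query $f$ is uniform on the unit sphere of the orthogonal complement of $F'$. It thus has the law of $\mathcal{GS}(g\mid F')$ for a fresh $g\sim\mathcal N(0,I_n)$. The symmetric statement holds for $O^\top$.*

*Proof.* We show by induction that, given the history, $O$ restricts to a Haar isometry from $F^\perp$ onto $F'^\perp$. The next query is fixed under this conditioning. A Haar isometry sends it to a uniform unit vector. Given that image, it is again Haar on the remaining complement. ∎

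### B. The Three Constraints

This subsection is only motivation. Expand the output in the frames:
$$x=\sqrt n\sum_k\alpha_kf_k,\qquad Ox=\sqrt n\sum_k\alpha_kf_k'.$$
Measure time by $t=\sum_{l\le k}\alpha_l^2$. Three constraints appear.

1. Each step delivers fresh Gaussian noise to exactly one side. If the side of $x$ has received variance $s(t)$, the side of $Ox$ has received $t-s(t)$.
2. The covariance of each side with its accumulated noise equals the variance of that noise.
3. The part of either side that is still unknown at time $t$ has mean square at most $1-t$.

We prove that there are no other constraints.

## III. The Incremental OAMP Framework

**Assumption 1.** The entries of $d$ and $h$ are bounded uniformly in $n$. Their empirical laws converge weakly to $\mu$ and $\nu$, respectively. Moreover, $\max_id_i\to\lambda_+:=\max\operatorname{supp}\mu$.

**Definition 2.** A *clock* is a function $s:[0,1]\to[0,1]$ with $s(0)=0$ such that both $s$ and $\bar s(t):=t-s(t)$ are nondecreasing. Clocks are 1-Lipschitz and form a compact set in the uniform norm.

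**Definition 3.** A pair $(X,H)$ with $\mathbb EX^2=1$ is *$(s,\delta)$-admissible* if a copy of it can be defined together with a filtration $(\mathcal F_t)_{t\in[0,1]}$ and an adapted process $M$ such that:

- $H$ is $\mathcal F_0$-measurable and $M_0=0$;
- for $t<t'$, the increment $M_{t'}-M_t$ has law $\mathcal N(0,s(t')-s(t))$ and is independent of $\mathcal F_t$;
- for all $t$,
$$|\mathbb E[XM_t]-s(t)|\le\delta,\qquad \mathrm{mmse}(X\mid\mathcal F_t)\le1-t+\delta.\tag{2}$$

When $\delta=0$ we say *$s$-admissible*.

The spectrum enters through one function. For $\lambda>\lambda_+$ let $\mathsf G(\lambda)=\int\mu(\mathrm du)/(\lambda-u)$, and set
$$\Phi(p)=\frac12\inf_{\lambda>\lambda_+}\Big[\lambda-\frac{1-p}{\mathsf G(\lambda)}\Big],\qquad p\in[0,1].\tag{3}$$
With $g=\mathsf G(\lambda)$, the bracket equals $\mathsf R(g)+p/g$, where $\mathsf R$ is the R-transform of $\mu$. The function $\Phi$ is a finite infimum of nondecreasing affine functions on $[0,1]$. It is therefore concave, nondecreasing and continuous, and $\Phi(1)=\lambda_+/2$. Define
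$$\mathrm{ALG}=\sup\Big\{\int_0^1\Phi(\dot s(t))\,\mathrm dt+\mathbb E[HX]\ :\ (X,H)\text{ is }s\text{-admissible},\ X\in\{\pm1\},\ H\sim\nu\Big\}.\tag{4}$$

**Theorem 1 (Main Result).** *Let Assumption 1 hold and fix $\epsilon>0$.*

*(a) For some $T$ independent of $n$, there is a $T$-query algorithm with output in $\{\pm1\}^n$ such that $\mathbb P(e_n(x)\ge\mathrm{ALG}-\epsilon)\to1$.*

*(b) There is $c>0$ such that, for all large $n$, every $cn$-query algorithm with output in $\{\pm1\}^n$ satisfies $\mathbb P(e_n(x)\ge\mathrm{ALG}+\epsilon)\le e^{-cn}$.*

The order $n$ in (b) cannot be improved in general, since $n$ queries reveal $O$.

**Remark 1.** If only $J$ is given, diagonalize it with a uniformly random basis in each eigenspace. This produces a Haar matrix $O$ in $O(n^3)$ operations. The algorithm in (a) then takes $O(n^2)$ further operations. Here a draw from a fixed scalar kernel, depending only on $\mu,\nu,\epsilon$, counts as one operation.

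**Theorem 2 (Attainable Laws).** *Let Assumption 1 hold. Let $\mathsf P$ and $\mathsf Q$ be the laws of $(X,H)$ and $(Z,D)$, where $H\sim\nu$, $D\sim\mu$ and $\mathbb EX^2=\mathbb EZ^2=1$. Put*
$$\mathrm{dist}(x)=W_2(\mathrm{emp}(x,h),\mathsf P)+W_2(\mathrm{emp}(Ox,d),\mathsf Q).$$

*(a) Suppose that, for some clock $s$, the pair $(X,H)$ is $s$-admissible and $(Z,D)$ is $\bar s$-admissible. Then for every $\epsilon>0$ there is a $2\lceil25/\epsilon^2\rceil$-query algorithm with $\mathbb P(\mathrm{dist}(x)\le\epsilon)\to1$.*

*(b) If no such clock exists, there is $c>0$ such that, for all large $n$, every $cn$-query algorithm satisfies $\mathbb P(\mathrm{dist}(x)\le c)\le e^{-cn}$.*

## IV. Examples and Numerical Values

In this section $h=0$.

### A. An Explicit Choice

Let $B$ be a Brownian motion and $u(t)=\sin(\pi t/2)$. Take
$$X=\mathrm{sign}(B_1),\qquad M_t=\sqrt{2/\pi}\,B_{u(t)},\qquad s(t)=\tfrac2\pi u(t),$$
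and let $\mathcal F_t$ be generated by $B$ up to time $u(t)$. Then $\mathbb E[XM_t]=s(t)$ and $\mathbb E\big[\mathbb E[X\mid\mathcal F_t]^2\big]=\frac2\pi\arcsin u(t)=t$. Hence, for every spectrum,
$$\mathrm{ALG}\ge\int_0^1\Phi\big(\cos(\pi t/2)\big)\,\mathrm dt.\tag{5}$$

### B. Consistency with the SK Model

For the semicircle law on $[-2,2]$ we have $\mathsf R(g)=g$ and $\Phi(p)=\sqrt p$. A control $X=\int u_t\,\mathrm dB_t$ with $\mathbb Eu_t^2=1$ is admissible with $M=\int\mathbb E[u_t]\,\mathrm dB_t$ and $\dot s=(\mathbb Eu_t)^2$. Its value is $\int|\mathbb Eu_t|\,\mathrm dt$. This is the control problem of [5], whose variance constraint appears in (2) as an inequality.

The explicit bound (5) gives $0.7627\ldots$. The numerical value of the SK maximum is $0.76317$ [20].

### C. The Random Orthogonal Model

Let $n$ be even, with half of the $d_i$ equal to $1$ and half equal to $-1$. Then $\mathsf G(\lambda)=\lambda/(\lambda^2-1)$, and (3) gives
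$$\Phi(p)=\sqrt{p(1-p)}\quad(p\le\tfrac12),\qquad\Phi(p)=\tfrac12\quad(p\ge\tfrac12).$$

**Theorem 3.** *For the ROM, $0.4654<\mathrm{ALG}<0.4736$. Moreover, for every $\epsilon>0$, $\mathbb P(\max_xe_n(x)\ge0.474-\epsilon)\to1$.*

The proof is in Appendix B. Thus configurations with $e_n\ge0.4738$ exist, but finding one requires order $n$ queries. For comparison, rounding a top eigenvector gives $1/\pi\approx0.318$.

## V. Proof of Theorems 1 and 2

The proofs of Lemmas 2–4 are collected in Appendix A.

### A. The Algorithm

Let $p_1,\dots,p_K\in[0,1]$. A pair $(X,H)$ with $\mathbb EX^2=1$ *follows* $(p_k)$ if there are a filtration $\mathcal F_0\subset\dots\subset\mathcal F_K$ and standard Gaussians $G_1,\dots,G_K$ with these properties. The variable $H$ is $\mathcal F_0$-measurable. Each $G_k$ is $\mathcal F_k$-measurable and independent of $\mathcal F_{k-1}$. Finally,
$$\mathbb E[XG_k]=\sqrt{p_k/K},\qquad\mathrm{mmse}(X\mid\mathcal F_k)\le1-k/K.$$

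An $s$-admissible pair follows
$$p_k=K\big(s(k/K)-s((k-1)/K)\big).\tag{6}$$
Indeed, take for $G_k$ the normalized increment of $M$, or an independent Gaussian if $p_k=0$.

**Proposition 1.** *Suppose $(X,H)$ follows $(p_k)$ and $(Z,D)$ follows $(1-p_k)$, where $H\sim\nu$ and $D\sim\mu$. With $2K$ queries one can compute $x,z\in\mathbb R^n$ such that:*

- *every $x_i$ lies in the support of $X$;*
- *$\mathrm{emp}(x,h)$ and $\mathrm{emp}(z,d)$ converge in $W_2$, in probability, to the laws of $(X,H)$ and $(Z,D)$;*
- *$\|Ox-z\|/\sqrt n\le4/\sqrt K+o_{\mathbb P}(1)$.*

*Proof. Step 1: scalar queries.* Put $a_k=\sqrt{p_k/K}$ and $b_k=\sqrt{(1-p_k)/K}$. Adjoin independent standard Gaussians $N_0,\dots,N_K$ to $\mathcal F_0$, and let $X^+=X+N_0/\sqrt K$. Then $\|\mathbb E[X^+\mid\mathcal F_{k-1}]\|^2\ge k/K$.

We construct $\mathcal F_{k-1}$-measurable variables $V_k$ such that $V_1,G_1,\dots,V_K,G_K$ are orthonormal and $\mathbb E[X^+V_k]=b_k$. Given $V_1,\dots,V_{k-1}$, let
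$$Y_k=\mathbb E[X^+\mid\mathcal F_{k-1}]-\sum_{l<k}(a_lG_l+b_lV_l).$$
This variable is orthogonal to $G_l$ and $V_l$ for all $l<k$. Since $a_l^2+b_l^2=1/K$,
$$\mathbb E[X^+Y_k]=\|Y_k\|^2\ge\frac kK-\frac{k-1}K\ge b_k^2.$$
We may therefore take
$$V_k=\frac{b_k}{\|Y_k\|^2}Y_k+\sqrt{1-\frac{b_k^2}{\|Y_k\|^2}}\,N_k.$$
The Gaussian $G_k$ is orthogonal to all earlier variables by independence.

Let $\hat X=\sum_k(a_kG_k+b_kV_k)$. This is the projection of $X^+$ onto the orthonormal system, so $\|X^+-\hat X\|^2=1/K$. Hence $\|X-\hat X\|\le2/\sqrt K$.

The same construction for $Z$ yields $V_k',G_k'$ and $\hat Z=\sum_k(b_kG_k'+a_kV_k')$ with $\|Z-\hat Z\|\le2/\sqrt K$.

*Step 2: the iteration.* Draw $n$ i.i.d. copies of $H$ and of $D$. Match them by rank to the entries of $h$ and $d$. The mean square mismatch tends to zero in probability. After relabeling coordinates accordingly, $O$ is still Haar and independent of these draws.

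On the first side, each coordinate generates the vector $(H,V_1,G_1,\dots,V_K,G_K,X)$ in this order. The second side does the same with $(D,V_1',G_1',\dots,V_K',G_K',Z)$. Round $k$ has three steps.

1. Form $v_k,v_k'\in\mathbb R^n$ by sampling $V_k$ and $V_k'$ in each coordinate from their conditional laws given that coordinate's earlier entries.
2. Query $f=\mathcal{GS}(v_k\mid F)$ to obtain $f'=Of$. Set $g_k'=\chi f'+F'F'^\top\zeta$, and then append $f,f'$ to the frames.
3. Query $f'=\mathcal{GS}(v_k'\mid F')$ to obtain $f=O^\top f'$. Set $g_k=\chi f+FF^\top\zeta$, and then append $f,f'$ to the frames.

At each use, $\zeta\sim\mathcal N(0,I_n)$ is fresh. The variable $\chi$ is a fresh chi variable whose number of degrees of freedom is the codimension of the frame. After round $K$, sample $X$ and $Z$ in each coordinate to get $x$ and $z$.

By Lemma 1, each $g_k$ and $g_k'$ is exactly standard Gaussian and independent of the past. On each side, the coordinates are therefore i.i.d. copies of the scalar vector. This gives the first two claims.

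*Step 3: the two sides agree.* By orthonormality and the law of large numbers, the normalized Gram matrix of $(v_1,g_1,v_2,g_2,\dots)$ tends to the identity. The same holds for $(g_1',v_1',g_2',v_2',\dots)$. Each $g_k$ or $g_k'$ also differs from $\sqrt n$ times the corresponding answer by $O_{\mathbb P}(1)$.

By induction, the columns of $\sqrt nF$ and $\sqrt nF'$ equal these two lists up to $o_{\mathbb P}(\sqrt n)$. Since $OF=F'$,
$$Ov_k=g_k'+o_{\mathbb P}(\sqrt n),\qquad Og_k=v_k'+o_{\mathbb P}(\sqrt n).$$
Let $\hat x,\hat z$ be the vectors of copies of $\hat X,\hat Z$. Then $O\hat x=\hat z+o_{\mathbb P}(\sqrt n)$. The third claim follows from Step 1 and the law of large numbers. ∎

### B. The Haar-Free Equivalent of an Arbitrary Algorithm

We use Föllmer's theorem [21], [22] in the following form. Let $\mathbb P$ be Wiener measure on $C([0,T];\mathbb R^n)$, with coordinate process $W$. Let $\mathbb P'$ have finite relative entropy $\Lambda$ with respect to $\mathbb P$. Then there is an adapted drift $\gamma$ such that $\tilde W=W-\int_0^\cdot\gamma_u\,\mathrm du$ is a $\mathbb P'$-Brownian motion in the filtration of $W$, and $\mathbb E'\int_0^T\|\gamma_u\|^2\,\mathrm du=2\Lambda$.

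**Proposition 2.** *There is an absolute constant $C$ with the following property. Let $\eta\le1/10$, $n\ge1/\eta$ and $\delta=\sqrt{\eta\log(1/\eta)}$. Suppose an $\eta n$-query algorithm satisfies $\mathbb P((x,Ox)\in\mathcal A)\ge e^{-\eta n}$ for a Borel set $\mathcal A$.*

*Then there are a clock $s$ and a random pair $(x,z)\in\mathcal A$ such that, for an independent uniform index $\iota\in[n]$, the pair $(x_\iota,h_\iota)$ is $(s,C\delta)$-admissible and $(z_\iota,d_\iota)$ is $(\bar s,C\delta)$-admissible.*

*Proof. Step 1: representation.* Fix a value of the private randomness for which the success probability is at least $e^{-\eta n}$. Let the algorithm also query its own output. Add dummy queries so that the frames have exactly $T=\lfloor\eta n\rfloor+1\le2\eta n$ columns. With $z=Ox$,
$$x=\sqrt n\sum_{k\le T}\alpha_kf_k,\qquad z=\sqrt n\sum_{k\le T}\alpha_kf_k',\qquad\|\alpha\|=1.$$
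By Lemma 1, we may generate the $k$-th answer by Gram–Schmidt from $g_k=W_k-W_{k-1}$, where $W$ is an $n$-dimensional Brownian motion.

Let $\mathcal R$ be the set of steps at which $f_k$ is the answer. At the other steps $f_k$ is the query, and it is determined by $g_1,\dots,g_{k-1}$.

*Step 2: freezing the coefficients.* The unit sphere of $\mathbb R^T$ has an $\eta$-net of size at most $(3/\eta)^T$ whose points have no zero coordinate. There are $2^T$ possible sets $\mathcal R$. Hence there are a net point $b$ and a set $\mathcal R_0$ such that the event
$$\mathcal A'=\{(x,z)\in\mathcal A,\ \mathcal R=\mathcal R_0,\ \|\alpha-b\|\le\eta\}$$
satisfies $\Lambda:=-\log\mathbb P(\mathcal A')\le C\delta^2n$.

Put $\mathbb P'=\mathbb P(\cdot\mid\mathcal A')$, which has relative entropy $\Lambda$. By Jensen's inequality, every $\Xi\ge0$ satisfies
$$\mathbb E'\Xi\le4\Lambda+4\log\mathbb Ee^{\Xi/4}.\tag{7}$$

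*Step 3: answers are close to the Gaussians.* Let $\omega_k\in\mathbb R^{k-1}$ be the coordinates of $g_k$ in the frame that receives the $k$-th answer. Let $\chi_k$ be the norm of the remaining component. Under $\mathbb P$, the $\omega_k$ are independent standard Gaussian vectors, and $\chi_k$ is a chi variable with $n-k+1$ degrees of freedom.

Let $\theta$ be deterministic and supported on $\mathcal R_0$, with $\|\theta\|\le1$. Pad the $\omega_k$ with zeros to length $T$. On $\mathcal A'$,
$$\Big\|\sum_k\theta_k(g_k-\sqrt nf_k)\Big\|^2\le2\Big\|\sum_k\theta_k\omega_k\Big\|^2+2\sum_k\theta_k^2(\chi_k-\sqrt n)^2.$$
Under $\mathbb P$, the vector $\sum_k\theta_k\omega_k$ is centered Gaussian with covariance at most $I_T$. Hence $\mathbb E\exp(\|\sum_k\theta_k\omega_k\|^2/4)\le2^{T/2}$. Gaussian concentration gives $\mathbb E\exp((\chi_k-\mathbb E\chi_k)^2/4)\le\sqrt2$ and $0\le\sqrt n-\mathbb E\chi_k\le T/\sqrt n$. By (7),
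$$\mathbb E'\Big\|\sum_k\theta_k(g_k-\sqrt nf_k)\Big\|^2\le C\delta^2n.\tag{8}$$

*Step 4: the clock.* For $u\in(k-1,k]$ put $b(u)=b_k$ and $\rho(u)=\mathbf 1\{k\in\mathcal R_0\}$. Let $\vartheta:[0,1]\to[0,T]$ be the inverse of $u\mapsto\int_0^ub^2$. With $\tilde W$ from Föllmer's theorem, define
$$s(t)=\int_0^{\vartheta(t)}\rho\,b^2\,\mathrm du,\qquad\mathbf M_t=\int_0^{\vartheta(t)}\rho\,b\,\mathrm d\tilde W,\qquad\mathcal F_t=\sigma\big(\iota,\ W_u:u\le\vartheta(t)\big).$$
Then $s$ is a clock. Under $\mathbb P'$, the coordinate $M_t=(\mathbf M_t)_\iota$ has the increments required by Definition 3.

Condition (2) is trivial at $t=0$. For $t>0$, write $\vartheta(t)=k-1+\varphi$ with $\varphi\in(0,1]$. Set
$$\theta_l=b_l\mathbf 1\{l\in\mathcal R_0\}\ \ (l<k),\qquad\theta_k=\varphi b_k\mathbf 1\{k\in\mathcal R_0\},\qquad\theta_l=0\ \ (l>k).$$
Then $\int_0^{\vartheta(t)}\rho\,b\,\mathrm dW=\sum_l\theta_lg_l+\mathbf B$, where
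$$\mathbf B=\mathbf 1\{k\in\mathcal R_0\}\,b_k\,(W_{k-1+\varphi}-W_{k-1}-\varphi g_k).$$
The event $\mathcal A'$ depends only on the $g_l$. Under $\mathbb P'$, the bridge term $\mathbf B$ is therefore still centered and independent of the $g_l$. It satisfies $\mathbb E'\|\mathbf B\|^2\le\varphi(1-\varphi)b_k^2n$.

Since $\int_0^Tb^2=1$, the Cauchy–Schwarz inequality shows that replacing $W$ by $\tilde W$ costs at most $2\Lambda$ in mean square. Together with (8), this gives
$$\mathbf M_t=\sqrt n\sum_l\theta_lf_l+\mathbf B+\mathbf r,\qquad\mathbb E'\|\mathbf r\|^2\le C\delta^2n.\tag{9}$$

*Step 5: admissibility.* By (9) and $\|\alpha-b\|\le\eta$,
$$\mathbb E'[x_\iota M_t]=\tfrac1n\mathbb E'[x^\top\mathbf M_t]=b^\top\theta+O(\delta)=s(t)+O(\delta).$$
For the second condition in (2), use the $\mathcal F_t$-measurable estimate
$$\xi=\mathbf M_t+\sqrt n\sum_{l\le k,\ l\notin\mathcal R_0}b_lf_l.$$
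Up to an error of mean square $C\delta^2n$, the difference $x-\xi$ equals
$$\sqrt n\sum_{l>k}b_lf_l+\sqrt n\,\mathbf 1\{k\in\mathcal R_0\}(1-\varphi)b_kf_k-\mathbf B.$$
The mean square of this vector, divided by $n$, is at most
$$\sum_{l>k}b_l^2+(1-\varphi)^2b_k^2+\varphi(1-\varphi)b_k^2=1-t.$$
Hence $\mathrm{mmse}(x_\iota\mid\mathcal F_t)\le1-t+C\delta$.

The same argument applies to $z$, with $\mathcal R_0$ replaced by its complement. The resulting clock is $\bar s$. ∎

### C. Passing to the Limit

**Lemma 2.** *For every $p\in[0,1]$ and $\epsilon>0$ there is a function $w$ of $D\sim\mu$ and of an independent random sign such that*
$$\mathbb Ew=\sqrt{1-p},\qquad\mathbb Ew^2=1,\qquad\mathbb E[Dw^2]\ge2\Phi(p)-\epsilon.$$

**Lemma 3.** *(i) Let $(X^j,H^j)$ be $(s^j,\delta_j)$-admissible, with $\delta_j\to0$ and $s^j\to s$ uniformly. If $(X^j,H^j)\to(X,H)$ in $W_2$, then $(X,H)$ is $s$-admissible.*

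*(ii) An $s$-admissible pair is $s'$-admissible for every clock $s'\ge s$ with $s'(1)=s(1)$.*

**Lemma 4.** *Let $(Z^j,D^j)$ be $(\bar s^j,\delta_j)$-admissible, where $D^j$ has the empirical law of $d$ in dimension $n_j\to\infty$. Suppose that $\delta_j\to0$, that $s^j\to s$ uniformly, and that $\frac12\mathbb E[D^j(Z^j)^2]\to e$. Then $e\le\int_0^1\Phi(\dot s')\,\mathrm dt$ for some clock $s'\ge s$ with $s'(1)=s(1)$.*

*Proof of Theorem 1(a).* Choose $s$ and $(X,H)$ within $\epsilon/4$ of the supremum in (4), and define $p_k$ by (6). By Jensen's inequality, $\frac1K\sum_k\Phi(p_k)\ge\int_0^1\Phi(\dot s)$.

Take $w_k$ from Lemma 2 with parameters $p_k$ and $\epsilon/2$. Put
$$Z=K^{-1/2}\sum_kw_kG_k',$$
where the $G_k'$ are independent standard Gaussians and the $w_k$ are $\mathcal F_0$-measurable. Then $(Z,D)$ follows $(1-p_k)$, and
$$\tfrac12\mathbb E[DZ^2]\ge\frac1K\sum_k\Phi(p_k)-\frac\epsilon4.$$
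Proposition 1 produces $x\in\{\pm1\}^n$ with
$$e_n(x)\ge\tfrac12\mathbb E[DZ^2]+\mathbb E[HX]-O(K^{-1/2})-o_{\mathbb P}(1).$$
Taking $K$ large proves the claim. ∎

*Proof of Theorem 1(b).* Suppose the claim fails. Then there are $\eta_j\to0$, dimensions $n_j\ge1/\eta_j$, and $\eta_jn_j$-query algorithms that reach $\mathrm{ALG}+\epsilon$ with probability at least $e^{-\eta_jn_j}$.

Proposition 2 gives clocks $s^j$, pairs $(X^j,H^j)$ and pairs $(Z^j,D^j)$. They are admissible for $s^j$ and $\bar s^j$, respectively, with errors tending to zero. Moreover $X^j\in\{\pm1\}$ and
$$\tfrac12\mathbb E[D^j(Z^j)^2]+\mathbb E[H^jX^j]\ge\mathrm{ALG}+\epsilon.$$
Pass to a subsequence along which $s^j\to s$, $(X^j,H^j)\to(X,H)$ in $W_2$, and the first term converges. Let $s'$ be the clock from Lemma 4. By Lemma 3, $(X,H)$ is $s'$-admissible. Its value in (4) is then at least $\mathrm{ALG}+\epsilon$, a contradiction. ∎

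*Proof of Theorem 2.* For (a), apply (6) and Proposition 1 with $K=\lceil25/\epsilon^2\rceil$, and rescale $x$ to norm $\sqrt n$.

For (b), suppose the claim fails. Apply Proposition 2 along a sequence $\eta_j\to0$, with the events $\{\mathrm{dist}(x)\le\eta_j\}$. By convexity of $W_2^2$, the resulting scalar laws converge to $\mathsf P$ and $\mathsf Q$. Along a subsequence the clocks converge to some $s$. Lemma 3(i) shows that $(X,H)$ is $s$-admissible and $(Z,D)$ is $\bar s$-admissible, contrary to the hypothesis. ∎

## VI. Conclusion and Outlook

We have found the exact value that algorithms with a sublinear number of matrix–vector products can reach in an orthogonally invariant Ising spin glass. A bounded number of OAMP iterations approaches it. In the ROM it lies strictly below the maximum.

Three questions remain.

- Our converse concerns the query model. We do not prove it for the Lipschitz class of [6], nor for all polynomial-time algorithms.
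- We do not determine the spectra for which (4) equals the ground-state energy of [10].
- For the ROM we bound (4) but do not solve it.

## Appendix A. Proofs of the Auxiliary Lemmas

### A. Proof of Lemma 2

If $p=0$, take $w=1$. This works because $2\Phi(0)\le\lim_{\lambda\to\infty}(\lambda-1/\mathsf G(\lambda))=\mathbb ED$.

Let $p>0$ and put $y_\lambda=1/((\lambda-D)\mathsf G(\lambda))$. Then $\mathbb Ey_\lambda=1$ and $\mathbb E[(\lambda-D)y_\lambda^2]=1/\mathsf G(\lambda)$. The quantity $(1-p)\mathbb Ey_\lambda^2$ is continuous in $\lambda$ and tends to $1-p<1$ as $\lambda\to\infty$.

If it equals $1$ for some $\lambda$, take $w=\sqrt{1-p}\,y_\lambda$. Then $\mathbb E[Dw^2]=\lambda-(1-p)/\mathsf G(\lambda)\ge2\Phi(p)$.

Otherwise it is below $1$ for all $\lambda$. Take $\lambda=\lambda_++\epsilon/2$ and
$$w=\sqrt{1-p}\,y_\lambda+\kappa\,\varsigma\,\mathbf 1\{D>\lambda_+-\epsilon/2\},$$
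where $\varsigma$ is the random sign and $\kappa$ is chosen so that $\mathbb Ew^2=1$. Then $\mathbb E[(\lambda-D)w^2]\le(1-p)/\mathsf G(\lambda)+\epsilon$, which gives the claim. ∎

### B. Proof of Lemma 3

(i) For rational $q\in[0,1]$ let $\xi_q^j=\mathbb E[X^j\mid\mathcal F_q^j]$. Every coordinate of $(X^j,H^j,(M_q^j,\xi_q^j)_q)$ is bounded in $L^2$. Hence a subsequence converges in law to some $(X,H,(M_q,\xi_q)_q)$.

For rational $q<q'$, the limit $M_{q'}-M_q$ has law $\mathcal N(0,s(q')-s(q))$. It is independent of $H$ and $(M_r,\xi_r)_{r\le q}$, because independence is preserved under weak limits. Fatou's lemma gives $\mathbb E(X-\xi_q)^2\le1-q$. The products $X^jM_q^j$ are bounded in $L^{4/3}$, so $\mathbb E[XM_q]=s(q)$. Convergence in $W_2$ gives $\mathbb EX^2=1$.

Let $\mathcal F_t$ be the completed $\sigma$-field generated by $H$ and $(M_q,\xi_q)_{q\le t}$. Extend $M$ to all $t$ by $L^2$ continuity. All requirements of Definition 3 pass to real $t$.

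(ii) Put $\kappa(t)=\max\{u:s(u)=s'(t)\}$. This function is nondecreasing and satisfies $\kappa(t)\ge t$. Use the filtration $\mathcal F_{\kappa(t)}$ and the process $M_{\kappa(t)}$. ∎

### C. Proof of Lemma 4

Fix $K$, put $t_k=k/K$, and suppress the index $j$. Let
$$Z_k=\mathbb E[Z\mid\mathcal F_{t_k}],\qquad\Delta_k=Z_k-Z_{k-1},\qquad r_k=\bar s(t_k)-\bar s(t_{k-1}),$$
where $r_k$ refers to the limiting clock. Along a subsequence, $\mathbb EZ_k^2\to q_k$ for every $k$. By (2), $q_k\ge t_k$ and $q_K=1$. Since $D$ is bounded and $\mathcal F_0$-measurable,
$$\mathbb E[DZ^2]=\mathbb E[DZ_0^2]+\sum_{k=1}^K\mathbb E[D\Delta_k^2]+o(1).$$
The first term is asymptotically at most $\lambda_+q_0=2q_0\Phi(1)$.

Let $\Gamma_k$ be the increment of the Gaussian process over $[t_{k-1},t_k]$. It is independent of $D$. Both $\mathbb E\Gamma_k^2$ and $\mathbb E[\Delta_k\Gamma_k]=\mathbb E[Z\Gamma_k]$ tend to $r_k$. In particular, $r_k\le q_k-q_{k-1}$.

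For $\lambda>\lambda_+$ and large $j$, the Cauchy–Schwarz inequality gives
$$(\mathbb E[\Delta_k\Gamma_k])^2\le\mathbb E[(\lambda-D)\Delta_k^2]\;\mathbb E\Gamma_k^2\;\mathbb E\frac1{\lambda-D}.$$
Therefore
$$\limsup_j\mathbb E[D\Delta_k^2]\le\lambda(q_k-q_{k-1})-r_k/\mathsf G(\lambda).$$

Let $\bar s_K$ be the piecewise linear function that vanishes on $[0,q_0]$ and satisfies $\bar s_K(q_k)=\bar s(t_k)$. Then $s_K(t)=t-\bar s_K(t)$ is a clock with $s_K(1)=s(1)$. Minimizing over $\lambda$ for each $k$ and summing yields
$$e\le\int_0^1\Phi(\dot s_K)\,\mathrm dt.$$
For $q\in[q_{k-1},q_k]$ we have $q\ge t_{k-1}$, and so $\bar s_K(q)\le\bar s(t_k)\le\bar s(q)+1/K$. Thus $s_K\ge s-1/K$.

Let $s'$ be a uniform subsequential limit of $s_K$. Then $s'\ge s$ and $s'(1)=s(1)$. For every $L$, Jensen's inequality gives
$$e\le\frac1L\sum_{l=1}^L\Phi\Big(L\big(s_K(l/L)-s_K((l-1)/L)\big)\Big).$$
Let $K\to\infty$ along the subsequence, and then $L\to\infty$. By Lebesgue's differentiation theorem and bounded convergence, $e\le\int_0^1\Phi(\dot s')\,\mathrm dt$. ∎

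## Appendix B. Proof of Theorem 3

Let $\mathsf h(m)$ be the entropy of a $\pm1$ variable with mean $m$. Put
$$\mathsf I(m)=\log2-\mathsf h(m)=\sum_{k\ge1}\frac{m^{2k}}{2k(2k-1)}.$$

### A. The Lower Bound on ALG

Substituting $p=\cos(\pi t/2)$ in (5) gives
$$\mathrm{ALG}\ge\frac13+\frac2\pi\int_0^{1/2}\sqrt{\frac p{1+p}}\,\mathrm dp=\frac13+\frac2\pi\Big(\frac{\sqrt3}2-\log\frac{1+\sqrt3}{\sqrt2}\Big)=0.46546\ldots$$

### B. The Upper Bound on ALG

Let $X\in\{\pm1\}$ be $s$-admissible. Take $t<t'$ with $\Delta s=s(t')-s(t)>0$. Put $G=(M_{t'}-M_t)/\sqrt{\Delta s}$ and $\hat G=\mathbb E[G\mid X,\mathcal F_t]$. By (2),
$$\Delta s=(\mathbb E[XG])^2=\big(\mathbb E[(X-\mathbb E[X\mid\mathcal F_t])\hat G]\big)^2\le(1-t)\,\mathbb E\hat G^2.$$
A law with mean $m$ has relative entropy at least $m^2/2$ with respect to $\mathcal N(0,1)$. Writing $\mathrm{Ent}$ for conditional entropy, we obtain
$$\frac{\Delta s}{2(1-t)}\le\tfrac12\mathbb E\hat G^2\le I(X;G\mid\mathcal F_t)\le\mathrm{Ent}(X\mid\mathcal F_t)-\mathrm{Ent}(X\mid\mathcal F_{t'}).$$

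Sum this over dyadic partitions of $[t_0,1]$ and use monotone convergence. The function $\mathsf h(m)$ is concave and decreasing in $m^2$, and $\mathbb E\big[\mathbb E[X\mid\mathcal F_{t_0}]^2\big]\ge t_0$. Hence
$$\int_{t_0}^1\frac{\dot s(t)}{2(1-t)}\,\mathrm dt\le\mathrm{Ent}(X\mid\mathcal F_{t_0})\le\mathsf h(\sqrt{t_0}).\tag{10}$$

For the ROM, $\mathsf R(g)=(\sqrt{1+4g^2}-1)/(2g)$ for all $g>0$. If $g_0^2=y(y-1)$ with $y>1$, then $\int_0^{g_0}\mathsf R=y-1-\frac12\log y$.

On $[0,t_0]$ use $\Phi\le\frac12$. On $[t_0,1)$ use $\Phi(p)\le\frac12(\mathsf R(g)+p/g)$ with $g=g_0(1-t)/(1-t_0)$. With (10), this gives
$$\int_0^1\Phi(\dot s)\,\mathrm dt\le\frac{t_0}2+\frac{1-t_0}{g_0}\Big[\frac{y-1}2-\frac{\log y}4+\mathsf h(\sqrt{t_0})\Big].$$
Choosing $\log y=4\mathsf h(\sqrt{t_0})$ yields
$$\mathrm{ALG}\le\frac{t_0}2+\frac{1-t_0}2\sqrt{1-e^{-4\mathsf h(\sqrt{t_0})}}.$$
At $t_0=0.64$ we have $e^{-4\mathsf h(0.8)}=0.1^{0.4}\,0.9^{3.6}=0.27244\ldots$, and the bound equals $0.47353\ldots$

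### C. The Lower Bound on the Maximum

Let $P$ be the projection onto the $-1$ eigenspace of $J$, so that $e_n(x)=\frac12-\|Px\|^2/n$. Put $\varepsilon=0.026$ and $\varrho_0=1-2\varepsilon=0.948$. Let $N$ count the $x\in\{\pm1\}^n$ with $\|Px\|^2\le\varepsilon n$.

The variable $\|Px\|^2/n$ has the $\mathrm{Beta}(n/4,n/4)$ law. Each $x$ is therefore counted with probability
$$\pi_n=e^{o(n)}(4\varepsilon(1-\varepsilon))^{n/4}=e^{o(n)}(1-\varrho_0^2)^{n/4}.$$

Consider $x,x'$ with overlap $\varrho=x^\top x'/n$, where $|\varrho|\le\varrho_0$. Let $S$ be the $2\times2$ matrix of $P$ in an orthonormal basis of their span. It has the matrix Beta density, proportional to $(\det S\,\det(I-S))^{n/4-3/2}$ on $0\prec S\prec I$ [23, Section 3.3]. By Laplace's method, the normalizing factor is $e^{o(n)}16^{n/4}$.

Put $\varepsilon_1=\|Px\|^2/n$ and $\varepsilon_2=\|Px'\|^2/n$. Let $u$ be the cosine of the angle between $Px$ and $Px'$. Let $v$ be the cosine of the angle between $(I-P)x$ and $(I-P)x'$. Then
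$$\det S\,\det(I-S)=\frac{\varepsilon_1\varepsilon_2(1-\varepsilon_1)(1-\varepsilon_2)(1-u^2)(1-v^2)}{(1-\varrho^2)^2}.$$
Also $\varrho=\sqrt{\varepsilon_1\varepsilon_2}\,u+\sqrt{(1-\varepsilon_1)(1-\varepsilon_2)}\,v$, and the two coefficients sum to at most $1$. Hence $|\varrho|\le\max(|u|,|v|)$, and so $(1-u^2)(1-v^2)\le1-\varrho^2$.

It follows that both configurations are counted with probability at most $e^{o(n)}\pi_n^2(1-\varrho^2)^{-n/4}$. For $|\varrho|>\varrho_0$ we use the trivial bound $\pi_n=e^{o(n)}\pi_n^2(1-\varrho_0^2)^{-n/4}$.

The fraction of pairs with overlap $\varrho$ is at most $e^{-n\mathsf I(\varrho)}$, and $\mathsf I$ increases with $|\varrho|$. Thus $\mathbb EN^2\le e^{o(n)}(\mathbb EN)^2$, provided that
$$\phi(\varrho):=\mathsf I(\varrho)+\tfrac14\log(1-\varrho^2)\ge0\quad\text{on }[0,\varrho_0].$$
In the power series of $\phi$, every coefficient after that of $\varrho^2$ is negative. So $\phi(\varrho)/\varrho^2$ is decreasing, and it suffices to check the endpoint:
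$$\phi(0.948)=1.224\log1.948+0.276\log0.052=0.81616\ldots-0.81599\ldots>0.$$
The second moment inequality now gives $\mathbb P(\max_xe_n(x)\ge0.474)\ge e^{-o(n)}$.

Finally, the maximum is a 1-Lipschitz function of $O$ in the Frobenius norm. Changing the sign of a row of $O$ does not change $J$, so we may take $O$ Haar on $SO(n)$. Deviations of size $t$ from the mean then have probability at most $2e^{-(n-2)t^2/24}$ [24, Theorem 5.17]. The mean is therefore at least $0.474-o(1)$, and the claim follows. ∎
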